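\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\vol}{\mathrm{vol}}

\title{Local trace formulae and\\ ball-homogeneous manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
A Riemannian manifold is ball-homogeneous if the volume of a small geodesic
ball depends only on its radius. A problem going back to Kowalski and Vanhecke
asks whether such a manifold must be locally homogeneous. We show that the
answer is negative in every dimension $n\ge 10$, even for closed analytic
manifolds and balls of all radii. The proof expresses the smoothed spectral
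projectors in terms of a fixed kernel transported by contact flows, and recovers
the distance from their asymptotics. In these examples all points also have the
same local spectral function, which answers a question of Wyman and Xi. The same
construction shows that Wolf's homogeneity conjecture fails for weakly
symmetric spaces.
\end{abstract}

\section{Introduction}

This paper is concerned with two measurements that can be made at a point of a
Riemannian manifold: the volumes of the balls centered there, and the diagonal
values of the smoothed spectral projectors. We shall show that both may be
independent of the point on a manifold that is not locally homogeneous.

Let $(M,g)$ be a connected Riemannian manifold, and let $B(p,r)$ be the metric ball
with center $p$ and radius $r$. Recall that $M$ is \textit{locally homogeneous} if
for any $p,p'\in M$ some isometry between neighborhoods of $p$ and $p'$ takes
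$p$ to $p'$. The following weaker notion was introduced by Kowalski and Vanhecke
\cite{kv}.

\begin{defn}
$M$ is \textit{ball-homogeneous} if the volume of every sufficiently small
geodesic ball depends only on its radius.
\end{defn}

The Taylor coefficients of $r\mapsto\vol\,B(p,r)$ are scalar curvature invariants at
$p$ \cite{gv}, so ball-homogeneity forces an infinite sequence of such invariants
to be constant. If \textit{all} scalar curvature invariants are constant, then $M$
is locally homogeneous \cite{ptv}. It is therefore natural to ask whether every
ball-homogeneous manifold is locally homogeneous (\cite{kv}; see also \cite{kpv},
\cite{cv}). This is clear for surfaces, since the first non-trivial coefficient is
a multiple of the scalar curvature. It has also been proved under additional curvature
hypotheses, for instance for semi-symmetric spaces \cite{cv}. To our knowledge, the
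general question has remained open.

There is a parallel question in spectral theory. Suppose that $M$ is closed,
let $\Delta\ge0$ be its Laplacian, and let $P_\lambda$ be the orthogonal projector
onto the $\lambda$-eigenspace of $\sqrt\Delta$. For a Schwartz function $\chi$ on $\R$,
the operator
\begin{equation}
\label{eqn:smoothing}
S_\chi=\int_{\R}\chi(\tau)\,e^{i\tau\sqrt\Delta}\,d\tau
=\sum_\lambda\left(\int_{\R}\chi(\tau)\,e^{i\tau\lambda}\,d\tau\right)P_\lambda
\end{equation}
has a smooth kernel, and the series of kernels converges uniformly. We call
$S_\chi(p,p)$ the \textit{local trace} at $p$. Knowing it for all $\chi$ amounts to
knowing the pointwise counting function $\sum_{\lambda\le\Lambda}P_\lambda(p,p)$.
Wyman and Xi \cite{wx} asked whether two points with the same counting function
must be related by an isometry, and proved that this is so for generic metrics.
Wang, Wyman and Xi \cite{wwx} showed that a closed surface on which all points
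have the same counting function is homogeneous.

Our approach to both questions has a parallel in Paoletti's local trace formula in
Toeplitz quantization \cite{p}. There one studies pointwise, before taking any
trace, the kernels of operators such as
\begin{equation}
\label{eqn:paoletti}
\int_{\R}\chi(\tau)\,e^{-i\lambda\tau}\,(\phi_{-\tau})^*\circ\Pi\,d\tau,
\end{equation}
where $\Pi$ is the Szeg\"{o} projector of a circle bundle and $\phi$ is a contact flow.
The kernel of $(\phi_{-\tau})^*\circ\Pi$ is $\Pi(\phi_{-\tau}(x),z)$, and $\Pi$ has a
universal scaling limit. Hence the asymptotics at $x$ are governed by the way in
which the flow displaces $x$, and the local trace concentrates on the fixed loci.

In our setting no such concentration occurs. On a round sphere the spectral projectors
have an exactly universal form, and the Reeb flow of an orthogonal complex
structure displaces all points by the same distance. The analogue of
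(\ref{eqn:paoletti}) then cannot distinguish one point from another. The manifolds
below have spectral projectors assembled from many such flows. Each flow commutes
with a transitive group of rotations, but there need not be one transitive group
that commutes with all of them.

\begin{defn}
A \textit{Clifford system} of rank $m$ on $\R^\ell$ is an $m$-tuple
$J=(J_1,\ldots,J_m)$ of skew-symmetric matrices satisfying
$J_aJ_b+J_bJ_a=-2\delta_{ab}\,I$.
\end{defn}

Let $X=S^{\ell-1}$ be the unit sphere, with $\ell\ge4$. A Clifford system determines
$m$ contact forms on $X$,
$$
\alpha_a(u)=\langle J_ax,u\rangle\qquad(x\in X,\ u\in T_xX).
$$
Fix $s\in\{0,1\}$, and let $Y=(S^{2s+1})^m$ be a product of unit spheres. Thus $Y$ is
either the torus $T^m=\R^m/2\pi\Z^m$ or $(S^3)^m$. Let $E_a$ be the unit vector field
generating scalar multiplication on the $a$-th factor
$S^{2s+1}\subseteq\mathbb{C}^{s+1}$, and let $\beta_a$ be the dual 1-form.

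\begin{defn}
For $\epsilon=(\epsilon_1,\ldots,\epsilon_m)\in(0,+\infty)^m$, we denote by $M_{J,\epsilon}$ the
manifold $X\times Y$ with the real analytic metric
\begin{equation}
\label{eqn:metric}
g=g_X+\Big(g_Y-\sum_a\beta_a^2\Big)+\sum_a(\beta_a+\epsilon_a\alpha_a)^2.
\end{equation}
\end{defn}

Our first result compares the kernels based at any two points.

\begin{thm}
\label{thm:kernel}
Let $J$ and $J'$ be Clifford systems of rank $m$ on $\R^\ell$, possibly equal.
Set $M=M_{J,\epsilon}$ and $M'=M_{J',\epsilon}$, with the same $s$ and $\epsilon$.
For any $p\in M$ and $p'\in M'$, there is a volume preserving analytic diffeomorphism
$\Phi:M\to M'$ with $\Phi(p)=p'$ such that for all $q\in M$:
\begin{enumerate}
\item $S'_\chi\big(p',\Phi(q)\big)=S_\chi(p,q)$ for every Schwartz function $\chi$;
\item $\dist_{M'}\big(p',\Phi(q)\big)=\dist_M(p,q)$.
\end{enumerate}
In particular, $\vol\,B(p,r)$ is independent of $p\in M$ for every $r>0$, and
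$$
S_\chi(p,p)=\frac{\mathrm{trace}(S_\chi)}{\vol(M)}\qquad(p\in M).
$$
\end{thm}

The second shows that these manifolds may nonetheless have few local isometries.

\begin{thm}
\label{thm:symmetry}
Suppose $m\ge3$ and $\ell\ge8$. Let $c_1,\ldots,c_m$ be distinct positive numbers, and set
$\epsilon=\eta\,c$. For all sufficiently small $\eta>0$, the following holds.
\begin{enumerate}
\item If $J_1J_2J_3\ne\pm I$, then no non-empty open subset of $M_{J,\epsilon}$ is locally
homogeneous.
\item If $s=0$ and the $J_a$'s generate the algebra of all real $\ell\times\ell$ matrices,
then every Killing field on a connected open subset of $M_{J,\epsilon}$ is a linear
combination of $E_1,\ldots,E_m$ with constant coefficients.
\end{enumerate}
\end{thm}

Together they give the main result of the paper.

\begin{thm}
\label{thm:main}
For every $n\ge10$, there is a real analytic metric on $S^7\times T^{n-7}$ such that:
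\begin{enumerate}
\item for every $r>0$, all balls of radius $r$ have the same volume;
\item all points have the same pointwise counting function;
\item no non-empty open subset is locally homogeneous.
\end{enumerate}
For $n=16$ and for every $n\ge18$, there is a metric with these properties and with
positive Ricci curvature on a closed simply connected $n$-manifold. In all cases the
metric may be chosen arbitrarily $\mathcal{C}^\infty$-close to a symmetric one.
\end{thm}

Thus both questions above have a negative answer. The failure of homogeneity can be
almost complete. For $m=8k$ the Clifford algebra is the full real matrix algebra of
size $16^k$ (\cite{lm}, \S I.4). By statement 2 of Theorem \ref{thm:symmetry}, we obtain
ball-homogeneous manifolds of dimension $16^k+8k-1$ whose local Killing algebra
has dimension only $8k$.

A third homogeneity criterion can be tested on the same family. An isometry
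$\gamma$ has \textit{constant displacement} if $\dist(p,\gamma p)$ is independent of $p$.
Wolf's homogeneity conjecture (see \cite{w-survey}) concerns Riemannian coverings
$\widetilde M\to\Gamma\backslash\widetilde M$ with $\widetilde M$ simply connected and
homogeneous. It asserts that the quotient is homogeneous if every element of $\Gamma$
has constant displacement. It is true when $\widetilde M$ is symmetric \cite{w}.
A counterexample, with $\Gamma$ finite cyclic and $\widetilde M=\mathrm{Sp}(2)$ carrying a
left invariant metric, has been announced by Xu and Deng \cite{xd}. We show that the
conjecture fails already for \textit{weakly symmetric} spaces, that is, those in which any
two points can be interchanged by an isometry \cite{bv}.

\begin{thm}
\label{thm:wolf}
There is a weakly symmetric metric on $S^7\times\R^7$ for which all translations of
$\R^7$ are isometries of constant displacement, while the compact quotient by
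$2\pi\Z^7$ is not homogeneous.
\end{thm}

For $s=0$ the metrics (\ref{eqn:metric}) are not new. Metrics of this form on products of
spheres and tori were used in \cite{ggsww} to produce isospectral deformations. Those
coming from Clifford systems are, up to the choice of the flat torus, the ones
studied by Szab\'{o} \cite{sz}. He showed that a homogeneous one can be isospectral to a
locally inhomogeneous one; see also \cite{as}. Statement 1 of Theorem
\ref{thm:symmetry} is a version of his observation, which we prove directly.

The isospectrality proofs follow Gordon's method \cite{g}: one decomposes under the
torus action and uses a different isometry of $X$ for each weight. That argument would
suffice for the diagonal values of the kernels. It does not control the distance,
which depends on all weights at once and in a nonlinear way. The new point in Theorem
\ref{thm:kernel} is that, once one variable of the kernel is fixed, a single map $\Phi$
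serves for all weights.

Finally, we remark that the question of Kowalski and Vanhecke is not settled here in
dimensions $3$ to $9$. Nor do we address the narrower class of D'Atri spaces \cite{kpv}.

\section{Preliminaries and Notation}

The Clifford relations imply that $\langle J_ax,x\rangle=0$ and
$\langle J_ax,J_bx\rangle=\delta_{ab}\|x\|^2$ for all $x\in\R^\ell$. Hence
\begin{equation}
\label{eqn:frame}
(x,J_1x,\ldots,J_mx)\ \text{ is orthonormal for every }x\in X.
\end{equation}
Let $R_a$ be the Killing field $x\mapsto J_ax$ on $X$; it is dual to $\alpha_a$. For
$\zeta\in\R^m$, set $J_\zeta=\sum_a\zeta_aJ_a$ and $R_\zeta=\sum_a\zeta_aR_a$. If $\|\zeta\|=1$,
then $J_\zeta$ is an orthogonal complex structure and $R_\zeta$ is the corresponding Reeb
field. Its flow is
\begin{equation}
\label{eqn:flow}
\phi^\zeta_\tau(x)=\cos(\tau)\,x+\sin(\tau)\,J_\zeta x.
\end{equation}

We regard vector fields on $X$ and on $Y$ as vector fields on the product. For $u$ tangent
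to $X$, set
$$
u^\sharp=u-\sum_a\epsilon_a\,\alpha_a(u)\,E_a.
$$
By (\ref{eqn:metric}), for $v$ tangent to $Y$ we have
\begin{equation}
\label{eqn:splitting}
g(u^\sharp+v,u^\sharp+v)=g_X(u,u)+g_Y(v,v).
\end{equation}

\begin{lem}
\label{lem:laplacian}
The Riemannian measure of $M_{J,\epsilon}$ is the product measure, and its Laplacian is
\begin{equation}
\label{eqn:laplacian}
\Delta=\Delta_X+\Delta_Y+2\sum_a\epsilon_a\,R_aE_a-\sum_a\epsilon_a^2\,E_a^2.
\end{equation}
\end{lem}

\begin{proof}
The first statement follows from (\ref{eqn:splitting}), because the map
$u+v\mapsto u^\sharp+v$ is unipotent. For a real smooth function $F$,
(\ref{eqn:splitting}) and (\ref{eqn:frame}) give
\begin{align*}
\|dF\|_g^2&=\Big\|d_XF-\sum_a\epsilon_a(E_aF)\,\alpha_a\Big\|^2+\|d_YF\|^2\\
&=\|d_XF\|^2+\|d_YF\|^2-2\sum_a\epsilon_a(R_aF)(E_aF)+\sum_a\epsilon_a^2(E_aF)^2.
\end{align*}
The fields $R_a$ and $E_a$ commute with each other and preserve the product measure.
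Integration by parts now gives (\ref{eqn:laplacian}).
\end{proof}

We next compute the Ricci tensor, which we also view as an endomorphism. Set
$$
h=\ell-2,\qquad\kappa=h-2\|\epsilon\|^2.
$$
The tangent bundle of $M_{J,\epsilon}$ is the orthogonal sum of
$$
\mathcal{D}=\{u^\sharp:\alpha_a(u)=0\ \forall a\},\qquad
\mathcal{E}=\{v\in TY:\beta_a(v)=0\ \forall a\},
$$
and the $m$ plane fields with orthonormal frames $(R_a^\sharp,E_a)$.

\begin{lem}
\label{lem:ricci}
$\Ric$ preserves this decomposition. It equals $\kappa$ on $\mathcal{D}$ and $2s$ on
$\mathcal{E}$, and its matrix in the frame $(R_a^\sharp,E_a)$ is
\begin{equation}
\label{eqn:block}
C_a=\begin{pmatrix}\kappa+2\epsilon_a^2&h\,\epsilon_a\\
h\,\epsilon_a&2s+h\,\epsilon_a^2\end{pmatrix}.
\end{equation}
\end{lem}

\begin{proof}
The $E_a$'s make $M_{J,\epsilon}$ a principal $T^m$-bundle over the Riemannian product
$L=X\times(Y/T^m)$. Here $Y/T^m$ is a point if $s=0$, and a product of $m$ two-spheres of
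curvature $4$ if $s=1$. The forms $\vartheta_a=\beta_a+\epsilon_a\alpha_a$ define a connection,
and $g=g_L+\sum_a\vartheta_a^2$. Let $\Omega_a=d\vartheta_a$, viewed as a form on $L$.

For such a metric, O'Neill's formulae (\cite{b}, Chapter 9) read
\begin{align*}
\Ric(u,v)&=\Ric_L(u,v)-\frac12\sum_a\langle\iota_u\Omega_a,\iota_v\Omega_a\rangle,\\
\Ric(u,E_a)&=\frac12\,(d^*\Omega_a)(u),\\
\Ric(E_a,E_b)&=\frac14\sum_i\langle\iota_{e_i}\Omega_a,\iota_{e_i}\Omega_b\rangle.
\end{align*}
In these formulae, tangent vectors $u,v$ to $L$ are identified with their horizontal lifts,
and $(e_i)$ is an orthonormal frame on $L$.

We have $\Omega_a=d\beta_a+\epsilon_a\,d\alpha_a$. The two summands live on different factors of
$L$, so their contributions add. If $s=0$, then $d\beta_a=0$ and $\mathcal{E}=0$. If $s=1$,
then $d\beta_a$ is twice an area form of the $a$-th two-sphere, and is parallel. It gives
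$\Ric=4-2=2$ on $\mathcal{E}$, contributes $2\delta_{ab}$ to $\Ric(E_a,E_b)$, and
does not contribute to the mixed terms.

For $u,v\in T_xX$ we have $d\alpha_a(u,v)=2\langle J_au,v\rangle$. Thus $\iota_ud\alpha_a$ is dual to
$2\big(J_au+\alpha_a(u)\,x\big)$, and
$$
\langle\iota_ud\alpha_a,\iota_ud\alpha_b\rangle=4\big(\delta_{ab}\|u\|^2-\alpha_a(u)\,\alpha_b(u)\big).
$$
The sum of this expression over an orthonormal basis of $T_xX$ is $4h\,\delta_{ab}$.
Moreover, $R_a$ is Killing and $\Ric_X=h\,g_X$, so $d^*d\alpha_a=2h\,\alpha_a$. We obtain
\begin{align*}
\Ric(u^\sharp,u^\sharp)&=\kappa\,\|u\|^2+2\sum_a\epsilon_a^2\,\alpha_a(u)^2,\\
\Ric(u^\sharp,E_a)&=h\,\epsilon_a\,\alpha_a(u),\\
\Ric(E_a,E_b)&=(2s+h\,\epsilon_a^2)\,\delta_{ab},
\end{align*}
which is the statement.
\end{proof}

The following function will detect the lack of homogeneity.

\begin{lem}
\label{lem:bracket}
Suppose $m\ge3$, and define $f=g\big([R_1^\sharp,R_2^\sharp],R_3^\sharp\big)$. Then
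$$
f(x,y)=2\,\langle J_1J_2J_3\,x,x\rangle.
$$
If $J_1J_2J_3\ne\pm I$, then $f$ is not constant on any non-empty open set. This hypothesis
always holds when $m\ge4$.
\end{lem}

\begin{proof}
The field $[R_1^\sharp,R_2^\sharp]$ projects to $[R_1,R_2]$, whose value at $x$ is
$(J_2J_1-J_1J_2)x=-2J_1J_2x$. By (\ref{eqn:splitting}),
$$
f(x,y)=-2\,\langle J_1J_2x,J_3x\rangle=2\,\langle J_3J_1J_2\,x,x\rangle
=2\,\langle J_1J_2J_3\,x,x\rangle.
$$
The matrix $J_1J_2J_3$ is symmetric and orthogonal. Unless it is $\pm I$, the function $f$
takes both values $\pm2$; being analytic, it is then not constant on any open set.
If $m\ge4$, then $J_1J_2J_3$ anticommutes with $J_4$, so it is not scalar.
\end{proof}

\section{Proof of Theorem \ref{thm:kernel}}

We first diagonalize (\ref{eqn:laplacian}). The operators $\Delta_Y,E_1,\ldots,E_m$ commute.
Hence $L^2(Y)$ is the orthogonal sum of the non-zero spaces
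$$
W_{\mu,\nu}=\big\{F:\ \Delta_YF=\mu F,\ \ E_aF=i\nu_aF\ \ \forall a\big\}
\qquad(\mu\ge0,\ \nu\in\Z^m).
$$
Let $Q_{\mu,\nu}(y,w)$ be the kernel of the orthogonal projector onto $W_{\mu,\nu}$. The group
$G=\mathrm{U}(s+1)^m$ acts transitively and isometrically on $Y$, preserving every $E_a$.
Therefore
\begin{equation}
\label{eqn:Q}
Q_{\mu,\nu}(by,bw)=Q_{\mu,\nu}(y,w)\qquad(b\in G).
\end{equation}

For each $\nu$, write $(\epsilon_1\nu_1,\ldots,\epsilon_m\nu_m)=\rho_\nu\,\zeta(\nu)$ with
$\rho_\nu\ge0$ and $\|\zeta(\nu)\|=1$; if $\nu=0$, take $\zeta(0)=(1,0,\ldots,0)$. By Lemma
\ref{lem:laplacian}, $\Delta$ acts on $\mathcal{C}^\infty(X)\otimes W_{\mu,\nu}$ as
\begin{equation}
\label{eqn:reduced}
\Delta_X+2i\rho_\nu\,R_{\zeta(\nu)}+\rho_\nu^2+\mu.
\end{equation}

Let $\mathcal{H}_j$ be the space of spherical harmonics of degree $j$ on $X$, and let $\Pi_j$
be the orthogonal projector onto it. By rotation invariance,
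$\Pi_j(x,z)=Z_j(\langle x,z\rangle)$ for a polynomial $Z_j$ that depends only on $j$ and $\ell$.
For a unit vector $\zeta$, the flow (\ref{eqn:flow}) splits $\mathcal{H}_j$ into the orthogonal
sum of the subspaces
$$
\mathcal{H}^\zeta_{j,k}=\{F\in\mathcal{H}_j:R_\zeta F=ikF\}\qquad(k\in\Z,\ |k|\le j),
$$
some of which are zero. The projector onto $\mathcal{H}^\zeta_{j,k}$ has the form
(\ref{eqn:paoletti}):
$$
\Pi^\zeta_{j,k}=\frac1{2\pi}\int_0^{2\pi}e^{-ik\tau}\,\big(\phi^\zeta_\tau\big)^*\circ\Pi_j\,d\tau.
$$
Its kernel is therefore
\begin{equation}
\label{eqn:local-formula}
\Pi^\zeta_{j,k}(x,z)=\frac1{2\pi}\int_0^{2\pi}e^{-ik\tau}\,
Z_j\Big(\cos(\tau)\,\langle x,z\rangle+\sin(\tau)\sum_a\zeta_a\langle J_ax,z\rangle\Big)\,d\tau.
\end{equation}

\begin{lem}
\label{lem:projector}
For every $\lambda\ge0$,
\begin{equation}
\label{eqn:projector}
P_\lambda\big((x,y),(z,w)\big)=\sum\Pi^{\zeta(\nu)}_{j,k}(x,z)\,Q_{\mu,\nu}(y,w),
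\end{equation}
where the sum is over a finite set of indices $(j,k,\mu,\nu)$ which does not depend on $J$.
\end{lem}

\begin{proof}
The spaces $\mathcal{H}^{\zeta(\nu)}_{j,k}\otimes W_{\mu,\nu}$ give an orthogonal decomposition of
$L^2(M)$, since the measure is the product measure. By (\ref{eqn:reduced}), $\Delta$ acts on
each of them as the scalar
$$
j(j+\ell-2)-2k\rho_\nu+\rho_\nu^2+\mu=(\ell-2)j+(j^2-k^2)+(k-\rho_\nu)^2+\mu.
$$
This number does not involve $J$, and it is at least $(\ell-2)j+\mu$. Thus it equals $\lambda^2$
for only finitely many indices, and $P_\lambda$ is the sum of the corresponding projectors.
\end{proof}

We can now construct $\Phi$. Write $p=(x,y)$ and $p'=(x',y')$. By (\ref{eqn:frame}), applied to
both systems, there is $A\in\mathrm{O}(\ell)$ such that
$$
Ax=x',\qquad AJ_ax=J'_ax'\quad(a=1,\ldots,m).
$$
We require these relations only at the single point $x$, so $A$ need not intertwine $J$ and
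$J'$. Choose $b\in G$ with $by=y'$, and define
$$
\Phi(z,w)=(Az,bw).
$$
This is an analytic diffeomorphism taking $p$ to $p'$. It preserves volume by Lemma
\ref{lem:laplacian}.

For all $z\in X$ and all $a$, we have
$$
\langle x',Az\rangle=\langle x,z\rangle,\qquad\langle J'_ax',Az\rangle=\langle J_ax,z\rangle.
$$
The kernel (\ref{eqn:local-formula}) depends on $J$, $x$ and $z$ only through these $m+1$
numbers. Its value for $J'$ at $(x',Az)$ therefore equals its value for $J$ at $(x,z)$,
simultaneously for all $j$, $k$ and $\zeta$. By (\ref{eqn:Q}) and Lemma \ref{lem:projector},
\begin{equation}
\label{eqn:equal-projectors}
P'_\lambda\big(p',\Phi(q)\big)=P_\lambda(p,q)\qquad(q\in M,\ \lambda\ge0).
\end{equation}
Statement 1 follows from (\ref{eqn:smoothing}).

For statement 2, take $\chi_t(\tau)=(4\pi t)^{-1/2}e^{-\tau^2/4t}$ with $t>0$. Then
$S_{\chi_t}=e^{-t\Delta}$. Varadhan's theorem (\cite{v}; see also \cite{hsu}, \S 5.2) states that
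on a closed connected Riemannian manifold
$$
\lim_{t\to0^+}\,-4t\,\log e^{-t\Delta}(p,q)=\dist(p,q)^2
$$
for every pair of points, including points on each other's cut locus. Applying it to both
sides of statement 1 gives statement 2.

Finally, take $J'=J$. By statement 2, the volume preserving map $\Phi$ sends $B(p,r)$ onto
$B(p',r)$, so these balls have the same volume. By statement 1 with $q=p$, the function
$S_\chi(p,p)$ is constant, and its integral is $\mathrm{trace}(S_\chi)$.\qed

\section{Proof of Theorem \ref{thm:symmetry}}

We shall recover the fields $R_a^\sharp$ and $E_a$ from the Ricci tensor. Let
$\lambda_a^-<\lambda_a^+$ be the eigenvalues of the matrix $C_a$ in (\ref{eqn:block}).

\begin{lem}
\label{lem:simple}
For all sufficiently small $\eta>0$, the $2m+2$ numbers $\lambda_a^\pm$, $\kappa$ and $2s$ are
pairwise distinct.
\end{lem}

\begin{proof}
We have $h\ge6>2s$. Expanding the roots of the characteristic polynomial of $C_a$ as
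$\eta\to0$ gives
\begin{align*}
\lambda_a^+&=\kappa+\Big(2+\frac{h^2}{h-2s}\Big)\,c_a^2\,\eta^2+O(\eta^4),\\
\lambda_a^-&=2s-\frac{2sh}{h-2s}\,c_a^2\,\eta^2+O(\eta^4).
\end{align*}
Thus $\kappa$ and the $\lambda_a^+$'s are distinct and tend to $h$, while the $\lambda_a^-$'s tend
to $2s$. If $s=1$, the second expansion completes the proof.

If $s=0$, then $\det C_a=-2h\,\epsilon_a^2\big(\|\epsilon\|^2-\epsilon_a^2\big)$. Dividing by
$\lambda_a^+=h+O(\eta^2)$, we get
$$
\lambda_a^-=-2\,c_a^2\big(\|c\|^2-c_a^2\big)\,\eta^4+O(\eta^6).
$$
The leading coefficients are non-zero. They are also distinct, because for $a\ne b$
$$
c_a^2\big(\|c\|^2-c_a^2\big)-c_b^2\big(\|c\|^2-c_b^2\big)
=(c_a^2-c_b^2)\big(\|c\|^2-c_a^2-c_b^2\big),
$$
and the last factor is positive since $m\ge3$.
\end{proof}

By Lemmas \ref{lem:ricci} and \ref{lem:simple}, each $\lambda_a^\pm$ is a constant simple
eigenvalue of $\Ric$. Choose a unit eigenvector field $U_a^\pm$ for it with constant
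coefficients in the frame $(R_a^\sharp,E_a)$. Then $R_a^\sharp$ and $E_a$ are in turn combinations
of $U_a^+$ and $U_a^-$ with constant coefficients.

Let us prove statement 1. An isometry between connected open sets maps each $U_a^\pm$ to
itself or to its negative. It therefore preserves the absolute value of each function
\begin{equation}
\label{eqn:structure}
g\big([U,U'],U''\big),\qquad U,U',U''\in\{U_1^\pm,\ldots,U_m^\pm\}.
\end{equation}
Suppose that a non-empty open set is locally homogeneous; we may assume that it is
connected. On it, the continuous functions (\ref{eqn:structure}) have constant absolute
value, and so are constant. The function $f$ is a linear combination of them with constant
coefficients, so it is constant there too. This contradicts Lemma \ref{lem:bracket}.

For statement 2, let $K$ be a local Killing field. Since $K$ preserves $g$ and $\Ric$, the field
$[K,U_a^\pm]$ is orthogonal to $U_a^\pm$ and lies in the same one-dimensional eigenspace.
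It therefore vanishes. Hence $K$ commutes with all the $E_a$'s and $R_a^\sharp$'s, and it
preserves the forms $\vartheta_a=g(E_a,\cdot)$.

Let us work in a small connected product neighborhood. As $s=0$, the $E_a$'s span $TY$, so
$K$ projects to a vector field on an open subset of $X$. The projection preserves
$g_X=g-\sum_a\vartheta_a^2$, and thus has the form $x\mapsto Dx$ with $D$ skew-symmetric. It
commutes with every $R_a$, so $D$ commutes with every $J_a$. By hypothesis $D$ is scalar,
whence $D=0$.

Consequently $K=\sum_ak_aE_a$ for some functions $k_a$. Since $d\vartheta_a$ is pulled back from
$X$, Cartan's formula gives $0=\mathcal{L}_K\vartheta_a=dk_a$.\qed

\section{Proof of Theorem \ref{thm:main}}

Identify $\R^8$ with $\mathbb{H}^2$, let $(\mathbf{e}_1,\mathbf{e}_2,\mathbf{e}_3)$ be the standard
imaginary quaternions, and set
$$
J_a(x_1,x_2)=(\mathbf{e}_ax_1,-\mathbf{e}_ax_2)\qquad(a=1,2,3).
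$$
This is a Clifford system, and $J_1J_2J_3(x_1,x_2)=(-x_1,x_2)$. Take
$\epsilon=\eta\,(1,2,3)$ with $\eta$ small. By Theorems \ref{thm:kernel} and \ref{thm:symmetry},
$M=M_{J,\epsilon}$ has the three required properties. For $s=0$ it is $S^7\times T^3$, of dimension
$10$. For $s=1$ it is $S^7\times(S^3)^3$, which is simply connected of dimension $16$.

In the remaining dimensions, consider the Riemannian product $M\times N$. If $s=0$, let $N$
be a flat torus. If $s=1$, let $N$ be a round sphere of dimension at least $2$, scaled so that
$\Ric_N=2$. On a product, squared distances add, and the spectral projectors are finite
sums of tensor products of those of the factors. In view of (\ref{eqn:equal-projectors}), the
products of the maps $\Phi$ with isometries of $N$ give properties 1 and 2.

In both cases $N$ contributes only the Ricci eigenvalue $2s$. By Lemma \ref{lem:simple},
the $\lambda_a^\pm$'s remain simple, and the argument based on (\ref{eqn:structure}) applies
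unchanged. This gives property 3.

As $\eta\to0$, the metric converges in $\mathcal{C}^\infty$ to the symmetric product metric.
When $s=1$, the latter has positive Ricci curvature, and so do all nearby metrics.\qed

\section{Proof of Theorem \ref{thm:wolf}}

Identify $\R^8$ with the octonions $\mathbb{O}$, and $\R^7$ with $\mathrm{Im}\,\mathbb{O}$. Left
multiplication, $J_\zeta x=\zeta x$, defines a Clifford system of rank $7$. Take $s=0$ and
$\epsilon_1=\cdots=\epsilon_7=\eta$, with any $\eta>0$. The universal cover of $M=M_{J,\epsilon}$ is
$\widetilde M=S^7\times\R^7$, with the complete metric
$$
g_X+\|d\theta+\eta\,\alpha\|^2,\qquad\alpha=(\alpha_1,\ldots,\alpha_7).
$$
Translations in $\theta\in\R^7$ are isometries, and the deck group is $2\pi\Z^7$.

Let $H$ be the group of pairs $(A,B)\in\mathrm{O}(8)\times\mathrm{O}(7)$ satisfying
$AJ_\zeta A^{-1}=J_{B\zeta}$ for all $\zeta$. For such a pair $A^*\alpha=B\alpha$, so
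$(x,\theta)\mapsto(Ax,B\theta)$ is an isometry of $\widetilde M$. The automorphism group $G_2$ of
$\mathbb{O}$, acting on both factors, is a subgroup of $H$ fixing $o=(1,0)$. We shall use the
classical fact that $G_2$ is transitive on orthonormal pairs in $\mathrm{Im}\,\mathbb{O}$
(\cite{ha}, Chapter 6).

\begin{lem}
\label{lem:weakly-symmetric}
$\widetilde M$ is weakly symmetric, and every translation has constant displacement.
\end{lem}

\begin{proof}
For a unit vector $\zeta\in\R^7$, the pair $(J_\zeta,B)$ with $Bv=2\langle v,\zeta\rangle\zeta-v$
belongs to $H$. Given $x\in S^7$, choose a unit imaginary octonion $\xi$ orthogonal to $x$. By
(\ref{eqn:frame}), the vectors $J_a\xi$ form an orthonormal basis of $\xi^\perp$. Hence
$x=J_\zeta\xi=J_\zeta J_\xi1$ for some unit $\zeta$. Thus $H$ is transitive on $S^7$, and
$\widetilde M$ is homogeneous.

Let $(u,v)\in T_o\widetilde M=\mathrm{Im}\,\mathbb{O}\oplus\mathrm{Im}\,\mathbb{O}$. Choose an
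orthonormal pair whose span contains $u$ and $v$. Some element of $G_2$ changes the sign of
both vectors of this pair, and so maps $(u,v)$ to $(-u,-v)$. By homogeneity, every geodesic
can be reversed about any of its points by an isometry. Reversing a geodesic segment about
its midpoint interchanges its endpoints, so $\widetilde M$ is weakly symmetric.

Now fix $v\in\R^7$ and $(x,\theta)\in\widetilde M$. Choose $(A,B)\in H$ with $Ax=1$. After composing
with an element of $G_2$, we may also assume that $Bv=v$. Then
$$
\dist\big((x,\theta),(x,\theta+v)\big)=\dist\big((x,0),(x,v)\big)=\dist\big((1,0),(1,v)\big),
$$
which is independent of $(x,\theta)$.
\end{proof}

It remains to show that $M$ is not homogeneous. By (\ref{eqn:laplacian}), the locally defined
functions $\theta_a$ are harmonic, so the $d\theta_a$'s are harmonic 1-forms on $M$. Their dual
vector fields are $V_a=E_a-\eta R_a^\sharp$. Here $h=6$ and $\kappa=6-14\eta^2$, and
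(\ref{eqn:block}) gives
$$
\Ric(V_a)=12\,\eta^3\,R_a^\sharp.
$$

A Killing field on a closed manifold preserves all harmonic forms. Any Killing field on $M$
therefore commutes with the $V_a$'s, hence with the $R_a^\sharp$'s, and so it annihilates $f$. If
$M$ were homogeneous, its Killing fields would span every tangent space, and $f$ would be
constant. Since $m=7$, this contradicts Lemma \ref{lem:bracket}.\qed

\end{document}
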